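# Jordan decomposition for ℓ-blocks of p-adic reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dat proved that every depth-zero $\overline{\mathbb Z}_\ell$-block of $\mathrm{GL}_n(F)$ is equivalent to a unipotent block of another group. We prove such a reduction for all reductive groups, including parameters whose centralizer is not a Levi subgroup. For unramified groups with connected centre we obtain the equivalence predicted by Langlands duality, for all odd $\ell\neq p$, and for $\ell=2$ under a mild condition. Combined with a theorem of Dat and Fintzen, this shows that, away from a few small primes, every block of a tame $p$-adic group is equivalent to a twisted unipotent block.

## 0. Introduction

Let $F$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $\mathbb F_q$ of characteristic $p$. Let $K$ be the completion of its maximal unramified extension, and put $k=\overline{\mathbb F}_q$. Fix a prime $\ell\ne p$ and put $\Lambda=\overline{\mathbb Z}_\ell$. Representations are smooth, with coefficients in $\Lambda$. Our equivalences are $\Lambda$-linear equivalences of abelian categories, so they also hold over $\overline{\mathbb F}_\ell$, over $\overline{\mathbb Q}_\ell$, and over any other $\Lambda$-algebra.

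A representation of a finite reductive group is *unipotent* if it lies in the sum of the unipotent $\ell$-blocks. A depth-zero representation $V$ of a $p$-adic group is *unipotent* if $V^{P^+}$ is a unipotent representation of $P/P^+$ for every parahoric subgroup $P$, with pro-$p$ radical $P^+$.

Dat's functoriality principle [D1] predicts that every block is equivalent to a unipotent block of a group dual to the centralizer of its inertial parameter.

### Previous results

* Dat [D2] constructed these equivalences in depth zero for groups of GL-type, where all centralizers are Levi subgroups.
* For groups split over $K$, Lanard [L1, L2] decomposed the depth-zero category $\operatorname{Rep}^0$ into factors $\operatorname{Rep}_\phi$ indexed by inertial parameters, and refined this decomposition.
* Dat and Fintzen [DF] reduced arbitrary depth to depth zero for tame groups.
* In characteristic zero, Zhu [Z] proved the tame categorical Langlands correspondence for unramified groups. The affine Hecke algebras of depth-zero Bernstein blocks have been compared with unipotent ones [O, EJ].
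* Dhillon, Li, Yun and Zhu [DLYZ] proved endoscopic equivalences for affine Hecke categories. They describe the correspondence between depth-zero and unipotent representations as expected, and as requiring further steps.
* For finite reductive groups, the integral Jordan decomposition is due to Bonnafé and Rouquier [BR] and Bonnafé, Dat and Rouquier [BDR] in the Levi case. Eteve [E3], extending Lusztig and Yun [LY], proved it in general when $\ell$ is not a torsion prime for the dual group.

To my knowledge, the reduction from depth zero to unipotent blocks with modular or integral coefficients was open beyond groups of GL-type.

### New results

Let $I_F^\ell$ be the kernel of the map from inertia to $\mathbb Z_\ell(1)$.

**Theorem A.** *Let $G$ be an unramified group over $F$ whose centre is a torus. If $\ell=2$, assume that $\pi_1(G_{\rm der})$ has odd order. Let $\phi:I_F^\ell\to\hat G(\overline{\mathbb Q}_\ell)$ be a tame inertial parameter, and let $G_\phi$ be the unramified group dual to its centralizer. Then*
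$$\operatorname{Rep}_\phi(G(F))\simeq\prod_{\alpha\in\ker(H^1(F,G_\phi)\to H^1(F,G))}\operatorname{Rep}^{\rm unip}(G_{\phi,\alpha}(F)).$$

The map on $H^1$ is defined by Kottwitz's isomorphism, and $G_{\phi,\alpha}$ is the pure inner form given by $\alpha$. For example, take $G=G_2$, $q\equiv1 \bmod 3$, $\ell\neq3$, and $\phi$ with centralizer $\mathrm{SL}_3$. Then $\operatorname{Rep}_\phi$ is the product of the unipotent categories of $\mathrm{PGL}_3(F)$ and of its two anisotropic pure inner forms.

In general, centralizers are disconnected. For a connected reductive $F$-group $H$, let $H(F)^0$ be the subgroup generated by the parahoric subgroups. A *group of type $H$* is a locally profinite group $\mathbf H$ with open normal subgroup $H(F)^0$, together with an action on $H$ by $F$-automorphisms compatible with conjugation. The main example is the group of $F$-points of a reductive group with identity component $H$. For a central extension $\kappa$ of $\mathbf H/H(F)^0$ by $\Lambda^\times$, let $\operatorname{Rep}^{\rm unip}(\mathbf H,\kappa)$ be the category of $\kappa$-projective unipotent representations.

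**Theorem B.** *Let $G$ be any connected reductive $F$-group and let $\ell\neq p$ be any prime. There is an explicit decomposition $\operatorname{Rep}^0(G(F))=\prod_x\operatorname{Rep}_x$ with the following properties.*

1. *$\operatorname{Rep}_x$ is equivalent to the twisted unipotent category $\operatorname{Rep}^1(\mathfrak D_x,N_x,\kappa_x)$ of an explicit diagram of finite reductive groups, defined in §1 and §4.*
2. *Suppose $G$ splits over a tame extension of ramification index $e$, and $\ell\nmid 2e$. Then $\operatorname{Rep}_x\simeq\operatorname{Rep}^{\rm unip}(\mathbf H_x,\kappa_x)$, where $\mathbf H_x$ is of type $H_x$ and $H_x$ splits over $K$.*
3. *If moreover $e=1$, one can take for $\mathbf H_x$ the $F$-points of a possibly disconnected reductive group dual to the centralizer of the inertial parameter. If $G$ is simply connected, $\kappa_x$ is trivial.*
4. *If $e=1$ and the centre of $G$ is a torus, the group in (3) is connected and $\kappa_x$ is trivial. This case also holds for $\ell=2$ if $\pi_1(G_{\rm der})$ has odd order.*

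**Corollary C.** *Let $G$ split over a tame extension of ramification index $e$, and let $W_0$ be its absolute Weyl group. Assume $p\nmid2|W_0|$ and $\ell\nmid 2pe|W_0|$. Then the category of all smooth $\Lambda$-representations of $G(F)$ is a product of categories $\operatorname{Rep}^{\rm unip}(\mathbf H,\kappa)$ as in Theorem B(2). For arbitrary $\ell\ne p$, it is a product of categories as in Theorem B(1).*

The proof also removes the restriction on $\ell$ from Eteve's Morita equivalence.

**Theorem D.** *Let $G$ be a connected reductive group over $\mathbb F_q$, let $\ell\ne p$ be arbitrary, and let $s\in G^*(\mathbb F_q)$ be a semisimple $\ell'$-element. Let $H$ be dual to $C^\circ_{G^*}(s)$, and let $A=\pi_0(C_{G^*}(s))(\mathbb F_q)$ act on $H$ by pinned automorphisms. Then $\Lambda[G(\mathbb F_q)]e_s$ is Morita equivalent to $\Lambda[H(\mathbb F_q)\rtimes A]e_1$, where $e_s$ and $e_1$ are the Broué–Michel idempotents of $G(\mathbb F_q)$ and $H(\mathbb F_q)$.*

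As in [D2], we do not prove compatibility with Langlands transfer on irreducible representations. We also do not decide whether $\kappa_x$ is trivial outside the stated cases.

### Method

Following [D2], we describe depth-zero representations by coefficient systems on the building. Using theorems of Eteve and Zhu, we describe representations of each reductive quotient as traces on Soergel bimodules. The diagram of categories for $G$ then becomes a *subdivision* of the diagram for the endoscopic group, so the two diagrams have the same limit. Finally, we present the stabilizer of an alcove as a subquotient of a group that acts by pinned automorphisms. Only finite-dimensional geometry over $k$ is used, so the characteristic of $F$ plays no role.

For a torsion abelian group we write $M=M_\ell\times M_{\ell'}$. Limits of categories are 2-limits.

## 1. Diagrams of finite reductive groups

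A *datum* $\mathfrak D$ consists of the following.

* A Euclidean affine space $\mathcal A$, a discrete reflection group $W$ with finitely many wall directions, and a chamber $C$. Let $\Phi$ be the set of half-spaces bounded by walls, and $\Delta\subset\Phi$ the simple ones. Call $J\subset\Delta$ *spherical* if $W_J$ is finite. Such $J$ index the faces $C_J$ of $C$.
* A lattice $Y$ with a $W$-action, and equivariant maps $a\mapsto\dot a\in Y^*$ and $a\mapsto a^\vee\in Y$ on $\Phi$, with $s_a(y)=y-\dot a(y)a^\vee$. For spherical $J$, the pairs $(\dot a,a^\vee)_{a\in J}$ must form a based root datum with Weyl group $W_J$.
* An automorphism $\sigma$ of these data, of finite order.

Let $G_J$ be the pinned reductive $k$-group attached to a spherical $J$. Its maximal torus is $T=Y\otimes k^\times$. For $J\subset J'$ it is a standard Levi subgroup of $G_{J'}$. We let $\sigma$ act on these groups by the pinned isomorphism composed with the $q$-Frobenius. Define
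$$\operatorname{Rep}(\mathfrak D)=\lim_{J=\sigma J}\operatorname{Rep}(G_J^\sigma),$$
where the transition functors are Harish-Chandra restrictions. Let $\operatorname{Rep}^1(\mathfrak D)$ be the subcategory of families of unipotent representations.

Let $\Theta$ be the group of characters of $\pi_1^{\rm tame}(T)=Y\otimes\hat{\mathbb Z}^{(p')}(1)$, with values in $\Lambda^\times$, of finite order prime to $\ell$. We fix a generator of $\hat{\mathbb Z}^{(p')}(1)$. The Frobenius $\sigma$ acts on $\pi_1^{\rm tame}(T)$ by $q$ times its action on $Y$. Its fixed points in $\Theta$ are the $\ell'$-characters of $T^\sigma$.

For $\theta\in\Theta$, the set $\Phi_\theta=\{a:\theta(a^\vee)=1\}$ is the set of half-spaces of a reflection subgroup $W(\theta)$. Let $\mathcal X$ be the set of triples $x=(\theta,D,g)$ such that:

* $D$ is a chamber of $\Phi_\theta$;
* $g\in W\sigma$ fixes $\theta$ and $D$, and has finite order on $\mathcal A$.

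Each triple gives an *endoscopic datum* $\mathfrak D_x=(\mathcal A,W(\theta),D,Y,g)$. The group $W$ acts on $\mathcal X$, and $w\in W$ gives an isomorphism $\mathfrak D_x\to\mathfrak D_{wx}$.

**Theorem 1.1.** *There is an equivalence between $\operatorname{Rep}(\mathfrak D)$ and the category of $W$-equivariant objects of $\prod_{x\in\mathcal X}\operatorname{Rep}^1(\mathfrak D_x)$, with the following properties.*

1. *It is equivariant for automorphisms of $\mathfrak D$.*
2. *Let $Z\subset T$ be a $\sigma$-stable subtorus killed by all roots. The action of $z\in Z^\sigma$ corresponds to that of $\theta(z)z$ on the factor $(\theta,D,g)$.*
3. *Let $T\to E$ be a $\sigma$-equivariant quotient torus killing all coroots. The equivalence is equivariant, compatibly with (1), for twisting by characters $\chi=\chi_{\ell'}\chi_\ell$ of $E^\sigma$. On the product, $\chi$ replaces $\theta$ by $\theta\chi_{\ell'}$ and twists by $\chi_\ell$. This remains true for coefficients and characters in any finite free local $\Lambda$-algebra.*

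## 2. Representations as traces on Soergel bimodules

### 2.1. Traces

Let $\mathcal S$ be a $\Lambda$-linear 2-category with an automorphism $\sigma$. Write $\mathcal S_{\theta',\theta}$ for the category of 1-morphisms $\theta\to\theta'$. A *trace* consists of linear functors $M_\theta:\mathcal S_{\theta,\sigma\theta}\to\operatorname{Mod}_\Lambda$ and isomorphisms
$$c_Z:M_\theta(X\cdot{}^\sigma Z)\to M_{\theta'}(Z\cdot X)\qquad(Z\in\mathcal S_{\theta',\theta},\ X\in\mathcal S_{\theta,\sigma\theta'}).$$
These must be natural in $X$ and $Z$, and satisfy $c_{Z'Z}=c_{Z'}c_Z$. Traces form a category $\operatorname{Tr}(\mathcal S,\sigma)$. A monoidal category is viewed as a 2-category with one object.

### 2.2. The results we quote

Let $R=\Lambda\otimes_{\mathbb Z_\ell}\mathbb Z_\ell[[Y\otimes\mathbb Z_\ell]]$. This is a local domain, with elements $e^y$ for $y\in\pi_1^{\rm tame}(T)$. Let $L_\theta$ be the rank-one $R$-local system on $T$ with monodromy $y\mapsto\theta(y)e^y$.

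Fix a $\sigma$-stable spherical $J$. Put $G=G_J$, with Borel subgroup $TU$. Let $\mathcal H=\bigoplus\mathcal H_{\theta',\theta}$ be the free monodromic Hecke category of sheaves on $U\backslash G/U$, as constructed in [E1] following [BY]. We use the following results, which hold for every $\ell\ne p$.

**(H1)** [E1; reviewed in E3]. The $!$- and $*$-extensions of the shifted local system $L_\theta$ from the Bruhat cells are compact objects $\Delta_{w,\theta},\nabla_{w,\theta}\in\mathcal H_{w\theta,\theta}$. They generate $\mathcal H$. The unit is $1_\theta=\Delta_{1,\theta}$. We have $\Delta_v*\Delta_w\simeq\Delta_{vw}$ when lengths add, and $\Delta_w$ has inverse $\nabla_{w^{-1}}$. The complex $R\operatorname{Hom}(\Delta_{v,\theta},\nabla_{w,\theta})$ is $R$ if $v=w$ and zero otherwise. Objects with both a $\Delta$-filtration and a $\nabla$-filtration are called *tilting*, and they are closed under convolution.

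**(H2)** [same references]. Let $s=s_a$ with $a\in J$. If $\theta(a^\vee)\neq1$, the map $\Delta_{s,\theta}\to\nabla_{s,\theta}$ is an isomorphism. If $\theta(a^\vee)=1$, its cone is $1_\theta/(e^{a^\vee}-1)$.

In the first case of (H2), put $T_{a,\theta}=\Delta_{s,\theta}$. In the second, let $T_{a,\theta}$ be the fibre of $\nabla_{s,\theta}\oplus1_\theta\to1_\theta/(e^{a^\vee}-1)$. These objects are tilting. Their convolutions form a 2-category $\mathcal T$ with object set $\Theta$.

View $X\in\mathcal H$ as a $G$-equivariant kernel $X(u,v)$ on $(G/U)^2$. Put
$$\operatorname{ch}(X)=R\Gamma_c\big(G/U,\ X(u,\sigma u)\big),$$
with a normalizing shift depending only on $T$. The complexes $\operatorname{ch}(X*\sigma_*Z)$ and $\operatorname{ch}(Z*X)$ both compute the compactly supported cohomology of $Z(u,v)\otimes X(v,\sigma u)$. This defines cyclic isomorphisms for $\operatorname{ch}$.

**(H3)** (Trace theorem, [E1]; see also [Z].) With this cyclic structure, $\operatorname{ch}$ identifies the categorical trace of Frobenius on $\mathcal H$ with $D(\Lambda G^\sigma)$. The categorical trace is the colimit of the twisted cyclic bar complex. The functor $\operatorname{ch}$ sends $\Delta_w\in\mathcal H_{\theta,\sigma\theta}$ to a shift of the $\theta$-summand of the cohomology of the Deligne–Lusztig variety $Y(w)$.

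**(H4)** ([E2]; independently [Z].) For tilting $X$, the complex $\operatorname{ch}(X)$ is a projective module in degree zero.

**Proposition 2.1.** *The functor $V\mapsto M_V=(\operatorname{ch}(-)\otimes_\Lambda V)_{G^\sigma}$ is an equivalence $\operatorname{Rep}(G^\sigma)\simeq\operatorname{Tr}(\mathcal T,\sigma)$. Unipotent representations correspond to traces supported at $\theta=1$.*

*Proof.* We may treat one finite orbit in $\Theta$ at a time. By (H1) and (H2), the objects of $\mathcal T$ are compact generators of $\mathcal H$. Their Hom complexes are free $R$-modules in degree zero. So continuous linear functors $\mathcal H^{\otimes n}\to D(\Lambda)$ are the same as multilinear functors on $\mathcal T^n$.

By (H3), the category of continuous linear functors $D(\Lambda G^\sigma)\to D(\Lambda)$ is the totalization of these functor categories. Restrict to functors whose values on $\mathcal T$ lie in $\operatorname{Mod}_\Lambda$. We get a totalization of ordinary categories. Its objects are given by an object in degree 0 and an isomorphism in degree 1 satisfying the cocycle condition in degree 2. This is $\operatorname{Tr}(\mathcal T,\sigma)$.

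On the other side, such a functor is given by tensoring with a complex $V$ of representations. The objects $\operatorname{ch}(X)$ for $X\in\mathcal T$ are projective generators, by (H3) and (H4). So the restriction says exactly that $V$ lies in degree zero.

The last assertion follows from the formula for $\operatorname{ch}(\Delta_w)$ in (H3). ∎

### 2.3. Soergel bimodules

For an automorphism $w$ of $R$, let $R_w$ be the twisted bimodule, so that $R_vR_w=R_{vw}$. Here and below, juxtaposition means $\otimes_R$. For $a\in\Phi$ put
$$B_a=\{(r,r')\in R\oplus R_{s_a}: r\equiv r' \bmod (e^{a^\vee}-1)\}.$$
We have $R_wB_aR_w^{-1}\simeq B_{wa}$ for $w\in W\rtimes\langle\sigma\rangle$.

Let $\mathcal S^J$ be the following 2-category with object set $\Theta$. For $a\in J$ it has a generating 1-morphism $\theta\to s_a\theta$. This generator is $B_a$ if $a\in\Phi_\theta$, and $R_{s_a}$ otherwise. The 1-morphisms are the bimodules isomorphic to composites of generators. The 2-morphisms are all bimodule maps.

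The next result is a form of Soergel's theorem; compare [BY, DLYZ, E3]. We give the argument to show that no condition on $\ell$ or on the centre is needed.

**Proposition 2.2.** *There is a canonical $\sigma$-equivariant equivalence $\mathbb V:\mathcal T\to\mathcal S^J$.*

*Proof.* Fix an Artin–Schreier sheaf on $\mathbb G_a$, defined over $\mathbb F_p$. Pull it back along the sum of the simple coordinates $U^-\to\mathbb G_a$ given by the pinning. Consider sheaves on $G/U$ that are equivariant for this character sheaf and free monodromic on the right.

By genericity, such sheaves have zero stalks off the open $U^-T$-orbit. Restriction to $T$ therefore identifies this category with $\bigoplus_\theta D(R)$. The right action of $\mathcal H$ on it gives a monoidal functor $\mathbb V$ to complexes of $R$-bimodules. The construction commutes with $\sigma$, because $\sigma$ preserves the pinning.

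The complex $\mathbb V(\Delta_{s_a,\theta})$ is $R\Gamma_c(\mathbb G_m,-)[1]$ of an Artin–Schreier sheaf tensored with a tame rank-one $R$-local system. This cohomology is free of rank one and lies in degree zero. The two $R$-actions differ by $s_a$. So $\mathbb V(\Delta_{s_a})\simeq R_{s_a}$, and (H1) gives $\mathbb V(\Delta_w)\simeq\mathbb V(\nabla_w)\simeq R_w$.

Suppose $\theta(a^\vee)=1$. The map $R_{s_a}\to R/(e^{a^\vee}-1)$ obtained from (H2) has fibre in degree zero, so it is onto. Since $R$ is local, it becomes the standard map after rescaling by a unit. Hence $\mathbb V(T_{a,\theta})\simeq B_a$.

It remains to prove full faithfulness. Consider the map
$$\operatorname{Hom}(1_\theta,X)\to\operatorname{Hom}(R,\mathbb VX),\qquad X\in\mathcal H_{\theta,\theta}.$$
It is bijective for $X=\nabla_w$. Indeed, both sides are $R$ if $w=1$, and both vanish otherwise, since $W_J$ acts faithfully on the domain $R$. On $\nabla$-filtered objects the left side is exact and the right side is left exact. By induction, the map is bijective for all $\nabla$-filtered $X$.

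A tilting object is an iterated extension of invertible objects, so it has a dual. By (H1) the dual is tilting. Full faithfulness now follows by adjunction. ∎

**Proposition 2.3.** *The equivalences $\operatorname{Rep}(G_J^\sigma)\simeq\operatorname{Tr}(\mathcal S^J,\sigma)$ have the following mutually coherent compatibilities.*

1. *Harish-Chandra restriction corresponds to restriction of traces along $\mathcal S^J\subset\mathcal S^{J'}$.*
2. *They commute with isomorphisms of data.*
3. *For $Z$ as in Theorem 1.1, an element $z\in Z^\sigma$ acts on $M_\theta(X)$ through left multiplication by $\theta(y)e^y$ on $X$. Here $y\in\pi_1^{\rm tame}(Z)$ lifts $z$.*
4. *Twisting by $\chi$ corresponds to the automorphism $\theta\mapsto\theta\chi_{\ell'}$, $e^y\mapsto\chi_\ell(y)e^y$ of $\mathcal S^J$, also after the coefficient extensions of Theorem 1.1.*

*Proof.* (1) Let $P\subset G_{J'}$ be the standard parabolic subgroup with Levi factor $G_J$. The Hecke category of $G_J$ consists of those kernels for $G_{J'}$ that are supported on pairs with the same image in $G_{J'}/P$.

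For such a kernel, $X(u,\sigma u)$ is supported on the fibres over the finite set $G_{J'}^\sigma/P^\sigma$. The fibre over the base point is $G_J/U_J$. Its inclusion gives
$$\operatorname{ch}_{J'}(X)=\operatorname{Ind}_{P^\sigma}^{G_{J'}^\sigma}\operatorname{ch}_J(X).$$
The same description applies to $Z(u,v)\otimes X(v,\sigma u)$, so this identification respects the cyclic isomorphisms.

Restriction of Whittaker sheaves to the same fibre is linear over the Hecke category of $G_J$, by base change. It commutes with restriction to $T$. So it identifies $\mathbb V_{J'}$ with $\mathbb V_J$ on that category, as monoidal functors.

(2) Every construction depends only on the pinned group and its Frobenius.

(3) Translating $u$ by $t\in Z$ translates the relative position of $(u,\sigma u)$ by $t^{-1}\sigma(t)$. So $Z^\sigma$ acts through the monodromy of $X$ along the Lang covering of $Z$.

(4) The Lang covering of $E$ and the character $\chi$ define a multiplicative rank-one local system $\mathcal K_\chi$ on $E$. Tensoring with its pullback is a monoidal automorphism of $\mathcal H$, and it acts compatibly on Whittaker sheaves. It multiplies the monodromy of $L_\theta$ by $\chi$, which gives the stated action on bimodules. Its pullback under the Lang map is constant, so $\operatorname{ch}$ is twisted by the corresponding character.

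All these identifications are base-change and projection-formula isomorphisms. They come from inclusions of fibres, from group isomorphisms, and from the maps to $E$. These maps commute strictly with each other, and $\mathcal K_\chi$ is multiplicative in $\chi$. This gives the coherence. ∎

For a set $I\subset\Phi$, let $\mathcal B_I$ be the monoidal category of bimodules generated by the $B_a$ with $a\in I$. Taking $\theta=1$ gives
$$\operatorname{Rep}^1(\mathfrak D)\simeq\lim_{J=\sigma J}\operatorname{Tr}(\mathcal B_J,\sigma).\tag{2.1}$$

The bimodule $B_a$ depends only on $s_a$ and on the submodule $\mathbb Z_\ell a^\vee\subset Y\otimes\mathbb Z_\ell$. So we obtain:

**Corollary 2.4.** *The category $\operatorname{Rep}^1(\mathfrak D)$, with its action of automorphisms, depends only on $(W,\Delta,\sigma)$, the module $Y\otimes\mathbb Z_\ell$, and the submodules $\mathbb Z_\ell a^\vee$.*

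## 3. Proof of Theorems 1.1 and D

Let $\mathcal P$ be the set of pairs $(x,f)$, where $x=(\theta,D,g)\in\mathcal X$ and $f\subset\overline D$ is a $g$-stable facet of $\Phi$. Order it by $(x,f)\le(x,f')$ if $f\subset\overline{f'}$. Let $I(D,f)$ be the set of simple half-spaces of $D$ whose walls contain $f$. Put
$$\mathcal C(x,f)=\operatorname{Tr}(\mathcal B_{I(D,f)},g).$$
Restriction of traces makes $\mathcal C$ a $W$-equivariant diagram of categories on $\mathcal P$. We compute its limit over the action category $W\ltimes\mathcal P$ in two ways.

### Step 1: the structure of $\mathcal S^J$

This step uses the minimal elements of [LY]. Let $C_\theta$ be the chamber of $\Phi_\theta$ containing $C$, and put $I_\theta=I(C_\theta,C_J)$. Call $w\in W_J$ *$\theta$-minimal* if $wC_\theta=C_{w\theta}$. We claim that
$$\mathcal S^J_{\theta',\theta}=\bigsqcup_{w}R_w\mathcal B_{I_\theta},\tag{3.1}$$
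where $w$ runs over the $\theta$-minimal elements with $w\theta=\theta'$. We also claim that there are no nonzero maps between different terms.

The right side is closed under composition, since $wI_\theta=I_{w\theta}$ for $\theta$-minimal $w$. It contains the generators: for $a\in J$, either $a\in I_\theta$, or $a\notin\Phi_\theta$ and $s_a$ is $\theta$-minimal.

Conversely, let $w$ be $\theta$-minimal. A minimal gallery from $C$ to $w^{-1}C$ stays in $C_\theta$, so it crosses no wall of $\Phi_\theta$. Thus $R_w$ is a composite of generators. For $b\in I_\theta$, choose $w\in W_J$ such that $w^{-1}C\subset C_\theta$ has $b$ as a simple half-space. Then $B_b\simeq R_w^{-1}B_{wb}R_w$ is a composite of generators.

Finally, an object of $R_w\mathcal B_{I_\theta}$ is filtered by bimodules $R_v$ with $v\in W_J\cap wW(\theta)$. These sets are disjoint for distinct minimal $w$, because $W(\theta)$ acts freely on its chambers. This proves the claim.

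### Step 2: traces on $\mathcal S^J$

Let $\mathcal X_J$ be the groupoid whose objects are the triples $(\theta,C_\theta,g)\in\mathcal X$ with $g\in W_J\sigma$. Its morphisms are the elements of $W_J$ carrying one triple to another. We claim that
$$\operatorname{Tr}(\mathcal S^J,\sigma)\simeq\lim_{x\in\mathcal X_J}\mathcal C(x,C_J).\tag{3.2}$$

Replace $X\in\mathcal S^J_{\theta,\sigma\theta}$ by $XR_\sigma$. By (3.1), the bimodules so obtained are the $BR_g$ with $B\in\mathcal B_{I_\theta}$ and $x=(\theta,C_\theta,g)\in\mathcal X_J$. Given a trace $M$, put $M_x(B)=M_\theta(BR_g)$.

The maps $c_Z$ for $Z\in\mathcal B_{I_\theta}$ make $M_x$ an object of $\mathcal C(x,C_J)$. For minimal $w$, the map $c_{R_w}$ gives an isomorphism
$$M_x(B)\simeq M_{wx}(R_wBR_w^{-1}).$$
Apply naturality and multiplicativity to $R_wZ\simeq(R_wZR_w^{-1})R_w$ and to $R_vR_w=R_{vw}$. They show that these are isomorphisms of traces and satisfy the cocycle condition.

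Conversely, given such a family $(M_x)$, the formula $c_{R_wZ}=c_{R_w}c_Z$ defines a trace. It is natural by the vanishing of maps between different terms of (3.1). It is multiplicative by the same two identities. This proves (3.2).

Under (3.2), restriction from $J'$ to $J$ keeps the components with $x\in\mathcal X_J$ and restricts each of them.

### Step 3: the first computation

Every object of $W\ltimes\mathcal P$ is isomorphic to one with $D=C_\theta$ and $f=C_J$. To see this, choose a chamber of $\Phi$ inside $D$ whose closure contains $f$, and move it to $C$.

The closed chamber $\overline C$ is a strict fundamental domain for $W$. Hence $g\in W\sigma$ stabilizes $C_J$ exactly when $\sigma J=J$ and $g\in W_J\sigma$. For the same reason, morphisms $(x',C_{J'})\to(x,C_J)$ exist only for $J\subset J'$, and they are then the morphisms $x'\to x$ in $\mathcal X_{J'}$.

So Proposition 2.3 and (3.2) give
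$$\lim_{W\ltimes\mathcal P}\mathcal C\simeq\lim_J\ \lim_{x\in\mathcal X_J}\mathcal C(x,C_J)\simeq\operatorname{Rep}(\mathfrak D).$$

### Step 4: the second computation

Fix $x=(\theta,D,g)$. Let $\mathcal P_x$ be the corresponding part of $\mathcal P$, and let $\mathcal Q_x$ be the poset of $g$-stable faces of $D$. Define $\pi:\mathcal P_x\to\mathcal Q_x$ by sending a facet to the face containing it. The diagram $\mathcal C|_{\mathcal P_x}$ is pulled back from a diagram on $\mathcal Q_x$. By (2.1) applied to $\mathfrak D_x$, the limit of the latter is $\operatorname{Rep}^1(\mathfrak D_x)$.

Let $d\in\mathcal Q_x$. Since $g$ has finite order, every nonempty $g$-stable convex set contains a fixed point. Therefore the sets $f^g$, for $f\in\mathcal P_x$ with $\pi(f)\le d$, are the cells cut out by a locally finite hyperplane arrangement in the nonempty convex set $(\overline d)^g$. Their closure order is the order of $\mathcal P_x$. The open stars of these cells are contractible. So the poset $\{f:\pi(f)\le d\}$ has the weak homotopy type of $(\overline d)^g$, and is contractible.

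By the cofinality criterion [Lu, 4.1.3.1], pullback along $\pi$ preserves limits. Hence
$$\lim_{\mathcal P}\mathcal C\simeq\prod_x\operatorname{Rep}^1(\mathfrak D_x).$$
Taking $W$-equivariant objects and comparing with Step 3 gives the equivalence of Theorem 1.1.

The functors used in Steps 2–4 are restriction functors. They commute with automorphisms of $\mathfrak D$ and with left multiplication by $e^y$ for $y\in\pi_1^{\rm tame}(Z)$. They also commute with the automorphisms in Proposition 2.3(4), which commute with $W$ and $\sigma$ and fix every $e^{a^\vee}$. Properties (1)–(3) now follow from Proposition 2.3, applied to $\mathfrak D$ and to each $\mathfrak D_x$. ∎

### Proof of Theorem D

Take $W$ finite, so that $\operatorname{Rep}(\mathfrak D)=\operatorname{Rep}(G(\mathbb F_q))$. By duality, $W$-orbits in $\mathcal X$ correspond to rational classes of semisimple $\ell'$-elements $s$. The datum $\mathfrak D_x$ is that of $H$, and the stabilizer of $x$ is $A$. So the factor attached to the orbit of $x$ is the module category of $\Lambda[H(\mathbb F_q)\rtimes A]e_1$.

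It remains to identify this factor with $e_s$. By [BR, Theorem A′], the summand $e_s$ is generated by the $\theta$-summands of $R\Gamma_c(Y(w))$ with $w\sigma\in W(\theta)g$, for $(\theta,D,g)$ in the orbit. By (H1) and (H2), the corresponding $\Delta_w$ is built by cones from objects in the corresponding term of (3.1). So the two decompositions agree. ∎

## 4. Extensions of a datum

The stabilizer of an alcove in a $p$-adic group need not preserve a pinning, and it need not split over the Iwahori subgroup. This section handles both problems.

An *extension* of $\mathfrak D$ is a group $N$ with normal subgroup $T^\sigma$, acting on $\mathfrak D$ and compatibly on the family of all $G_J$. We require that:

* the isomorphisms $G_J\to G_{nJ}$ commute with $\sigma$ and with the inclusions, and preserve $T$ and the Borel subgroups;
* $T^\sigma$ acts by inner automorphisms;
* the action of $N$ on $T^\sigma$ is conjugation in $N$.

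Thus $n\in N$ acts by a pinned isomorphism followed by a rescaling $d(n)\in((k^\times)^\Delta)^\sigma$ of the simple root groups.

Put $\Omega=N/T^\sigma$, and let $\kappa$ be a central extension of $\Omega$ by $\Lambda^\times$. Let $\operatorname{Rep}(\mathfrak D,N,\kappa)$ be the category of $\kappa$-twisted $N$-equivariant objects of $\operatorname{Rep}(\mathfrak D)$ on which the two actions of $T^\sigma$ agree. Define $\operatorname{Rep}^1(\mathfrak D,N,\kappa)$ in the same way. We omit $\kappa$ when it is trivial.

### 4.1. Presentations

A *presentation* $\mathsf P$ consists of:

* a datum $\mathfrak D^+$ with torus $T^+$, and a group $A$ acting on it, hence acting on the groups $G_J^+$ by pinned isomorphisms;
* a quotient torus $T^+\to E$, written $t\mapsto\bar t$, that kills the coroots and has connected kernel $T$;
* a subtorus $Z\subset T^+$ killed by the roots;
* a 1-cocycle $c:A\to E^\sigma$;
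* an $A$-equivariant injective homomorphism $\iota:Z^\sigma\to A$, whose image acts trivially on $\mathfrak D^+$, with $c(\iota z)=\bar z^{-1}$.

Here $T$ and $Z$ must be stable under $\sigma$ and $A$. The kernels $G_J$ of $G_J^+\to E$ come from a datum $\mathfrak D$. It has the extension
$$N=\{(t,\alpha)\in T^{+\sigma}\rtimes A:\bar t=c(\alpha)\}\big/\{(z^{-1},\iota z):z\in Z^\sigma\}.$$
By Lang's theorem, $\Omega=A/\iota Z^\sigma$.

Every extension has a *standard presentation*. Take $E=(k^\times)^\Delta$ and $G_J^+=G_J\rtimes E$, with $E$ rescaling the simple root groups. The Coxeter relations of $W$ involve only spherical subsets, so these groups define a datum $\mathfrak D^+$. Take
$$A=N,\qquad c=d,\qquad Z=\{(t,d(t)^{-1}):t\in T\},\qquad \iota(t,d(t)^{-1})=t.$$
The map $n\mapsto((1,d(n)),n)$ identifies $N$ with the group presented.

**Lemma 4.1.** *$\operatorname{Rep}(\mathfrak D,N,\kappa)$ is equivalent to the category of $V\in\operatorname{Rep}(\mathfrak D^+)$ equipped with:*

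(a) *a grading $V=\bigoplus_{\epsilon\in E^\sigma}V_\epsilon$ such that $hV_\epsilon=V_{\bar h\epsilon}$ for $h\in G_J^{+\sigma}$;*

(b) *a $\kappa$-twisted $A$-equivariant structure such that $\alpha V_\epsilon=V_{\alpha(\epsilon)c(\alpha)^{-1}}$;*

*and satisfying:*

(c) *$\iota z$ acts as $z$, for all $z\in Z^\sigma$.*

*Proof.* The functor is $V\mapsto V_1$. By Lang's theorem, $G_J^{+\sigma}/G_J^\sigma=T^{+\sigma}/T^\sigma=E^\sigma$. So induction from $G_J^\sigma$ to $G_J^{+\sigma}$ is an inverse. ∎

Let $\mathcal M(\mathsf P,\kappa)$ be the category defined by (a)–(c) with two changes. We require $V\in\operatorname{Rep}^1(\mathfrak D^+)$, and we replace $E^\sigma$ by its quotient $E_\ell^\sigma$.

Gradings can be expressed by twisting. For a character $\chi$ of $E^\sigma$, multiplication by $\chi(\epsilon)$ on $V_\epsilon$ is an isomorphism $u_\chi:V\to V\otimes\chi$. These satisfy
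$$u_\chi u_{\chi'}=u_{\chi\chi'},\qquad \alpha u_\chi\alpha^{-1}=(\alpha\chi)(c(\alpha))\,u_{\alpha\chi}.\tag{4.1}$$

The $E_{\ell'}^\sigma$-grading is equivalent to the family of $u_\chi$ for $\chi\in\Xi:=\operatorname{Hom}(E_{\ell'}^\sigma,\Lambda^\times)$.

The $E_\ell^\sigma$-grading is a comodule structure over $\Lambda[E_\ell^\sigma]$. It is equivalent to the map $u_\chi$ for the universal character with values in that ring, with multiplicativity imposed over its tensor square. Both rings are finite free local $\Lambda$-algebras. So Theorem 1.1(3) transports both gradings, together with the relations (4.1).

**Lemma 4.2.** $\operatorname{Rep}^1(\mathfrak D,N,\kappa)\simeq\mathcal M(\mathsf P,\kappa)$.

*Proof.* We use the standard behaviour of Lusztig series under restriction from $G_J^{+\sigma}$ to $G_J^\sigma$. It shows that $V_1$ is unipotent exactly when $V$ lies in the product of the categories $\operatorname{Rep}^1(\mathfrak D^+)\otimes\chi$, for $\chi\in\Xi$. These categories are mutually orthogonal, and $\Xi$ permutes them simply transitively. So taking the unipotent component of $V$ is an equivalence. ∎

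### 4.2. The decomposition

For a triple $x\in\mathcal X$ of $\mathfrak D$, let $A_x$ be its stabilizer in $W\rtimes A$. Let $\mathfrak D_x^+$ be $\mathfrak D_x$ with torus $T^+$ in place of $T$. The group $W$ acts trivially on $E$ and on $Z$. So, with $c$ pulled back to $A_x$,
$$\mathsf P_x=(\mathfrak D_x^+,A_x,E,Z,c,\iota)$$
is a presentation. It defines an extension $N_x$ of $\mathfrak D_x$. The quotient $\Omega_x=N_x/T^g$ is the stabilizer of $x$ in $W\rtimes\Omega$.

**Theorem 4.3.** *There are central extensions $\kappa_x$ of $\Omega_x$ and an equivalence*
$$\operatorname{Rep}(\mathfrak D,N)\simeq\prod_{x\in\mathcal X/(W\rtimes\Omega)}\operatorname{Rep}^1(\mathfrak D_x,N_x,\kappa_x).$$
*If $E=1$, and either $Z=1$ or $A_x$ is abelian, then $\kappa_x$ is trivial.*

*Proof.* Apply Lemma 4.1, and then Theorem 1.1 for $\mathfrak D^+$. An object becomes a family of $E_\ell^\sigma$-graded unipotent objects, indexed by the triples $x^+=(\theta^+,D,g)$ of $\mathfrak D^+$. The family is equivariant for the central extension of $\Xi\rtimes(W\rtimes A)$ by $\Lambda^\times$ defined by (4.1). It satisfies (c), and the $\ell$-part of the degree rule in (b).

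The sequence $1\to T^g\to T^{+g}\to E^\sigma\to1$ is exact. So $\Xi$ acts freely on the triples $x^+$, with quotient $\mathcal X$. Therefore the orbits are indexed by $\mathcal X/(W\rtimes\Omega)$, and the stabilizer of $x^+$ is a central extension $\hat A_x$ of $A_x$ by $\Lambda^\times$. On each orbit, an equivariant family is the same as an $\hat A_x$-equivariant object at one point $x^+$.

The operators $z^{-1}\iota z$ commute with $W$ and with the $u_\chi$, and $A$ permutes them. So (c) need only be imposed at $x^+$. By Theorem 1.1(2), it says there that $\theta^+(z)^{-1}\iota z$ acts as $z$.

The elements $\theta^+(z)^{-1}\iota z$ form a normal subgroup of $\hat A_x$. Indeed, suppose $u_\chi\alpha w$ fixes $x^+$. Then $\theta^+(z)=\chi(\overline{\alpha z})\theta^+(\alpha z)$. Conjugation by $u_\chi\alpha w$ sends $\iota z$ to $\chi(\overline{\alpha z})\iota(\alpha z)$, so it preserves this subgroup.

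Let $\kappa_x$ be the quotient of $\hat A_x$ by this subgroup. The factor attached to the orbit is then $\mathcal M(\mathsf P_x,\kappa_x)$, and Lemma 4.2 gives the equivalence.

If $E=1$, then $\hat A_x=A_x\times\Lambda^\times$. If also $Z=1$, this is $\kappa_x$ itself. If instead $A_x$ is abelian, then $\kappa_x$ is an abelian extension, and it splits because $\Lambda^\times$ is divisible. ∎

### 4.3. Splitting at $\ell$

Call $\mathsf P$ *$\ell$-split* if there is a subgroup $A'\subset A$ with
$$A'\cdot\iota Z^\sigma=A,\qquad A'\cap\iota Z^\sigma=\iota Z_{\ell'}^\sigma,\qquad c(A')\subset E_{\ell'}^\sigma.$$
Call $N$ *$\ell$-split* if its standard presentation is. This means that $N=T_\ell^\sigma\rtimes N'$ for a subgroup $N'$ such that every $d(n)$, for $n\in N'$, has order prime to $\ell$.

**Lemma 4.4.** *If $\mathsf P$ is $\ell$-split, then so is every $\mathsf P_x$. Moreover,*
$$\operatorname{Rep}^1(\mathfrak D,N,\kappa)\simeq\operatorname{Rep}^1(\mathfrak D,T^\sigma\rtimes\Omega,\kappa),$$
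*where $\Omega$ acts by pinned isomorphisms.*

*Proof.* For the first claim, take $A_x\cap(W\rtimes A')$.

For the second, note that central $\ell'$-elements act trivially on unipotent representations. So in $\mathcal M(\mathsf P,\kappa)$ the action of $A'$ factors through $A'/\iota Z_{\ell'}^\sigma=\Omega$, with no shift of the grading. Condition (c) extends any such action uniquely to $A=\iota Z_\ell^\sigma\rtimes A'$.

Thus $\mathcal M(\mathsf P,\kappa)$ is unchanged if we replace $(A,Z,c)$ by $(\Omega,1,1)$. The latter presents $T^\sigma\rtimes\Omega$. Apply Lemma 4.2. ∎

## 5. p-adic groups

### 5.1. Coefficient systems

Let $H$ be a connected reductive $F$-group, and let $\mathbf H$ be a group of type $H$. Let $\sigma$ be the Frobenius. Choose a $\sigma$-stable alcove $C$ in a $\sigma$-stable apartment $\mathcal A$ of the reduced building of $H(K)$.

By Bruhat–Tits theory, the affine Weyl group and the reductive quotients of the parahoric subgroups give a datum $\mathfrak D$. By Lang's theorem, the simple affine root groups admit a $\sigma$-stable pinning. Such a pinning identifies the reductive quotients with the $G_J$. Let $N$ be the stabilizer of $(\mathcal A,C)$ in $\mathbf H$, modulo its intersection with the pro-$p$ radical of the Iwahori subgroup. It is an extension of $\mathfrak D$, with $\Omega=\mathbf H/H(F)^0$.

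**Proposition 5.1.** *We have $\operatorname{Rep}^0(\mathbf H,\kappa)\simeq\operatorname{Rep}(\mathfrak D,N,\kappa)$, and the unipotent subcategories correspond.*

*Proof.* Consider equivariant coefficient systems $(V_f)$ on the building of $H(F)$ such that $P_f^+$ acts trivially on $V_f$, and $V_{f'}\simeq V_f^{P_{f'}^+}$ for $f\subset\overline{f'}$. Lanard's theorem [L3] states the following for a connected reductive group: the functor $V\mapsto(V^{P_f^+})_f$ is an equivalence from depth-zero representations to such systems, with inverse the homology $H_0$.

The same holds for $\mathbf H$. Given a system, apply Lanard's theorem to the simply connected cover $H_{\rm sc}$. It identifies $V_f$ with the invariants of $P_{{\rm sc},f}^+$ in $H_0$. Since $P_f^+$ fixes $V_f$, these are also the invariants of $P_f^+$. Conversely, for $V$ of depth zero, the map $H_0\to V$ is onto. Its kernel is a depth-zero representation of $H_{\rm sc}(F)$ with no $P_{{\rm sc},f}^+$-invariants, so it vanishes.

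Finally, $\overline C^\sigma$ is a strict fundamental domain for $H(F)^0$, and the stabilizers are the parahoric subgroups. So $H(F)^0$-equivariant systems form the category $\operatorname{Rep}(\mathfrak D)$. The group $\mathbf H$ is generated by $H(F)^0$ and the stabilizer of $(\mathcal A,C)$. The intersection of these two subgroups acts on the families through $T^\sigma$. ∎

Proposition 5.1 and Theorem 4.3 prove **Theorem B(1)**. From now on, $(\mathfrak D,N)$ is attached to $G(F)$. It remains to realize the targets as groups.

### 5.2. Splitting lemmas

**Lemma 5.2.** *If $G$ splits over a tame extension of ramification index $e$ and $\ell\nmid2e$, then $N$ is $\ell$-split for a suitable pinning.*

*Proof.* Put $L=K(\varpi^{1/e})$ and $M=\varpi^{\mathbb Z/e}\cdot k_{\ell'}^\times\cdot(1+\mathfrak m_L)$. Then $L^\times=k_\ell^\times\times M$. This decomposition is Galois-stable, and $-1\in M$.

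The group $G_K$ is quasi-split. So $\operatorname{Gal}(L/K)$ preserves a pinning of the split group $G_L$, with maximal torus $\mathsf T$. Let $\dot N$ be the group generated by $X_*(\mathsf T)\otimes M$ and the Tits lifts $n_w$ of the Weyl group. The normalizer of $\mathsf T$ in $G(L)$ is $(X_*(\mathsf T)\otimes k_\ell^\times)\rtimes\dot N$. Taking invariants, the normalizer in $G(K)$ is $T_\ell\rtimes\dot N^{\operatorname{Gal}(L/K)}$.

The Frobenius of $G$ is that of its quasi-split form, twisted by an element of the adjoint group that stabilizes $(\mathcal A,C)$. By Lang's theorem, we may take this element in the adjoint version of $\dot N$. Then $\sigma$ preserves the semidirect product above.

Both $\dot N$ and $\sigma$ permute the sets $M\cdot X_\alpha$ of multiples of Chevalley vectors. Each simple affine root line is spanned by the reduction of a Galois-orbit sum of such multiples. So $\sigma$, and the stabilizer of $C$ in $\dot N^{\operatorname{Gal}(L/K)}$, permute these spanning vectors up to $k_{\ell'}^\times$. By Lang's theorem, we can rescale the vectors by $k_{\ell'}^\times$ to obtain a $\sigma$-stable pinning. Take $N'$ to be the image of the $\sigma$-fixed part of that stabilizer. ∎

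The proof applies without change when $e=1$ and the split group is enlarged by a finite group of pinned automorphisms, provided that the Frobenius has the form just used.

Now suppose $G$ splits over $K$, with root system $\Sigma$ and Weyl group $W_0$. Let $\breve N$ be the analogue of $N$ over $K$. It is an extension of $\breve\Omega=Y/\mathbb Z\Sigma^\vee$ by $T$, and $N=\breve N^\sigma$. Let $Z_0\subset T$ be the common kernel of the roots.

**Lemma 5.3.** *The stabilizer $S\subset\breve N$ of a pinning of the simple affine root groups is an abelian extension of $\breve\Omega$ by $Z_0$.*

*Proof.* On each irreducible factor, let $\sum m_a\dot a=0$ be the relation among the simple affine roots, with coefficient 1 at the affine node. Surjectivity of $S\to\breve\Omega$ means that $\breve N$ preserves the monomials $\prod c_a^{m_a}$ in the coordinates of a pinning. This condition does not depend on the pinning.

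Granting surjectivity, the commutator of lifts of two given elements of $\breve\Omega$ varies algebraically with the pinning. It lies in $Z_0$ and in a fixed coset of the torus generated by the coroots, hence in a finite set. So it too is independent of the pinning.

We may therefore use Chevalley vectors $X_a$, with a factor $\varpi$ at the affine nodes. Lift $\omega\in\breve\Omega$ to $\lambda(\varpi)n_w$. These lifts multiply, and permute the $X_a$, up to signs. If $p=2$ the signs vanish in $k$, and we are done.

Suppose $p$ is odd. Work first over $\mathbb Z[\mu_{2^\infty}][t^{\pm1}]\subset\mathbb C(t)$, with $t$ in place of $\varpi$. By Kostant [K], the cyclic element $\sum X_a$ is regular semisimple. Also, on each factor the monomial $\prod c_a^{m_a}$ is, up to a nonzero scalar, the value of an invariant polynomial at $\sum c_aX_a$. So our lifts preserve the monomials.

We can thus multiply each lift by a torus element of 2-power order so that it permutes the $X_a$ exactly. The corrected lifts centralize $\sum X_a$, so they lie in a torus and commute. Now specialize to $K$ with $t\mapsto\varpi$. ∎

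**Lemma 5.4.** *Suppose $G$ splits over $K$, and neither $Y^*/\mathbb Z\Sigma$ nor $Y/\mathbb Z\Sigma^\vee$ has $\ell$-torsion. Then $N$ is $\ell$-split. Moreover, the same torsion conditions hold for $\Sigma_\theta=\{\alpha:\theta(\alpha^\vee)=1\}$, for every $\theta\in\Theta$.*

*Proof.* The first condition puts $(Z_0)_\ell$ inside a torus. So $\sigma-1$ is onto on $(Z_0)_\ell$, and $(S/(Z_0)_{\ell'})^\sigma\to\Omega$ is onto. This is an abelian extension by a finite $\ell$-group. It splits by the second condition.

Take the preimage in $S$ of a section and multiply it by $T_{\ell'}$. The result is a $\sigma$-stable extension of $\Omega$ by $T_{\ell'}$. By Lang's theorem, its fixed points give $N'$.

For the last claim, it suffices to treat $\mathbb Z\Sigma^\vee/\mathbb Z\Sigma_\theta^\vee$ and $\mathbb Z\Sigma/\mathbb Z\Sigma_\theta$ with $\Sigma$ irreducible. Let $\sum_{i\ge0}m_i\alpha_i^\vee=0$ be the relation for the extended Dynkin diagram of $\Sigma^\vee$. After conjugation, $\theta$ is the exponential of a point of the fundamental alcove. Its coordinates $v_i$ lie in $\mathbb Z_{(\ell)}$ and satisfy $\sum m_iv_i=1$.

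The $\alpha_i$ with $v_i=0$ form a basis of $\Sigma_\theta$. So the torsion of the first quotient has order $\gcd\{m_i:v_i\ne0\}$, which is prime to $\ell$. For the second quotient, use the dual relation $\sum m_i'\alpha_i=0$, in which $m_0'=1$ and $m_i'\mid m_i$. ∎

### 5.3. Proof of Theorem B(3), B(4) and Theorem A

Let $G$ split over $K$, and fix $x=(\theta,D,g)$. Let $H_\theta$ be the split group with cocharacter lattice $Y$ and roots $\Sigma_\theta$. Let $\Pi_\theta\subset W_0$ be the stabilizer of $\theta$ and of a positive system in $\Sigma_\theta$. It is the component group of the centralizer of $\theta$ in $\hat G$. Put $\tilde H=H_\theta\rtimes\Pi_\theta$, using pinned automorphisms.

Write the action of $g$ as $t^\lambda w\tau$. Here $t^\lambda$ is translation by a coweight of $G_{\rm ad}$, the element $w$ lies in the Weyl group of $\Sigma_\theta$, and $\tau$ preserves the positive system. Lift $g$ to the automorphism $\operatorname{Ad}(\lambda(\varpi)n_w)\circ\tau$ of $\tilde H$. This makes sense because the centre of $G$ is central in $\tilde H$. A power of the lift is conjugation by an element of order at most 2, so the lift has finite order.

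Twisting the Frobenius by this lift defines an $F$-group $\tilde H_x$. Put $\mathbf H_x=\tilde H_x(F)$. Its diagram of reductive quotients at the alcove $D$ is that of $\mathfrak D_x$. Its extended affine Weyl group over $K$ is the stabilizer of $\theta$ in $Y\rtimes W_0$. Hence its group $\Omega$ consists of the elements that fix $\theta$ and $D$ and commute with $g$. This is $\Omega_x$.

The extensions attached to $G(F)$ and to $\mathbf H_x$ are both $\ell$-split. For odd $\ell$ this is Lemma 5.2. For $\ell=2$, in the situation of (4), it is Lemma 5.4; there $\Pi_\theta=1$, by Steinberg's connectedness theorem. By Theorem 4.3, Lemma 4.4 and Proposition 5.1,
$$\operatorname{Rep}_x\simeq\operatorname{Rep}^1(\mathfrak D_x,T^g\rtimes\Omega_x,\kappa_x)\simeq\operatorname{Rep}^{\rm unip}(\mathbf H_x,\kappa_x).$$
Here any $\ell$-split presentation of $N$ may be used.

**Simply connected groups.** In this case $N=T^\sigma$. Use the presentation with $E$, $A$ and $Z$ trivial. Then $\kappa_x$ is trivial by Theorem 4.3. This completes (3).

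**Connected centre.** In this case $\Pi_\theta=1$, so $\tilde H_x$ is connected and $\Omega_x\subset Y/\mathbb Z\Sigma_\theta^\vee$ is abelian. Since $Z_0$ is a torus, $S^\sigma\to\Omega$ is onto. So $N$ has the presentation
$$\mathfrak D^+=\mathfrak D,\qquad E=1,\qquad A=S^\sigma,\qquad Z=Z_0.$$

This presentation is $\ell$-split, with $A'=S^\sigma\cap N'$. Indeed, write $s\in S^\sigma$ as $tn'$ with $t\in T_\ell^\sigma$ and $n'\in N'$. The equation $d(t)d(n')=1$ forces $d(t)=d(n')=1$.

The group $A_x$ embeds in $\Omega_x\times S^\sigma$, which is abelian by Lemma 5.3. So $\kappa_x$ is trivial by Theorem 4.3. This proves (4).

**The index set in Theorem A.** Assume also that $G$ is quasi-split. Tame parameters $\phi$ are the $\sigma$-stable $W_0$-orbits in $\Theta$. By its definition through Lusztig series [L1], and by (H3), $\operatorname{Rep}_\phi$ is the product of the factors with $\theta$ in the orbit $\phi$.

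These factors are indexed by $(W\rtimes\Omega)$-orbits of triples with $g\in W\sigma$. Equivalently, they are indexed by $(Y\rtimes W_0)$-orbits of triples in which $g\in(Y\rtimes W_0)\sigma$ has trivial class in the coinvariants $\breve\Omega_\sigma$.

Fix $\theta$, and let $D$ be the fundamental alcove of $G_\phi$. The stabilizer of $(\theta,D)$ is $\breve\Omega_\phi=Y/\mathbb Z\Sigma_\theta^\vee$. We have $g=\omega\sigma_\phi$, where $\omega\in\breve\Omega_\phi$ and $\sigma_\phi$ is the Frobenius of $G_\phi$. The orbit is determined by the class of $\omega$ in $(\breve\Omega_\phi)_{\sigma_\phi}$.

Given that this class maps to zero in $\breve\Omega_\sigma$, the element $g$ has finite order on $\mathcal A$ exactly when the class is torsion. By Kottwitz's isomorphism, the torsion subgroups of these two groups of coinvariants are $H^1(F,G_\phi)$ and $H^1(F,G)$. So the index set is the kernel in Theorem A. By construction, $\tilde H_x$ is the corresponding inner form. ∎

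### 5.4. Proof of Theorem B(2)

By Lemmas 5.2 and 4.4,
$$\operatorname{Rep}_x\simeq\operatorname{Rep}^1(\mathfrak D_x,T^g\rtimes\Omega_x,\kappa_x).$$

**The group $H_x$.** Translations in $W$ fix $\theta$, so they preserve $\Phi_\theta$. Hence $W(\theta)$ is the affine Weyl group of a reduced root system $\Sigma_x$, whose coroots lie in $Y\otimes\mathbb Q$.

Consider the translation given by reflecting in two consecutive walls of $\Phi$ parallel to $a$. By Bruhat–Tits theory, it is the average of an inertia orbit of absolute coroots. The element $a^\vee$ is a multiple of it by a divisor of $2e$. For $a\in\Phi_\theta$, the corresponding coroot of $\Sigma_x$ is once or twice this translation. So $a^\vee$ is a $\mathbb Z_{(\ell)}^\times$-multiple of a coroot of $\Sigma_x$.

Let $Y_{\rm ad}$ be the coweight lattice of $\Sigma_x$. Let $Y'\subset Y\otimes\mathbb Q$ be the lattice that equals $Y$ at $\ell$ and equals $Y_{\rm ad}\oplus Y^{W(\theta)}$ at all other primes. Let $H$ be the split group with cocharacter lattice $Y'$ and roots $\Sigma_x$.

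The element $g$ and the elements of $\Omega_x$ act on $Y'$ and on the apartment of $H$. As in §5.3, each lifts to an automorphism $\operatorname{Ad}(\lambda(\varpi)n_w)\circ\tau$ of $H$. Use the lift of $g$ to define an $F$-form $H_x$, with Frobenius $\sigma_x$.

**The group $\mathbf H_x$.** Put
$$T'=Y_{\rm ad}\otimes\big(k_{\ell'}^\times(1+\mathfrak m_K)\big).$$
By the choice of $Y'$, this is a subgroup of $H(K)$. The lifts above multiply correctly up to $T'$. Let $\dot\Omega$ be the group of pairs consisting of an element of $\Omega_x$ and a $T'$-multiple of its lift. It is an extension of $\Omega_x$ by $T'$, normalized by $\sigma_x$. By Lang's theorem, $\dot\Omega^{\sigma_x}\to\Omega_x$ is onto. Set
$$\mathbf H_x=\big(H_x(F)^0\rtimes\dot\Omega^{\sigma_x}\big)\big/\{(t,t^{-1}):t\in T'^{\sigma_x}\}.$$

This is a group of type $H_x$, with $\mathbf H_x/H_x(F)^0=\Omega_x$. The group $\dot\Omega$ and the Frobenius $\sigma_x$ permute the simple affine Chevalley vectors up to $k_{\ell'}^\times$. So, as in Lemma 5.2, the extension attached to $\mathbf H_x$ is $\ell$-split. Its datum agrees with $\mathfrak D_x$ in the sense of Corollary 2.4, compatibly with $\Omega_x$.

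Corollary 2.4, Lemma 4.4 and Proposition 5.1 now give $\operatorname{Rep}_x\simeq\operatorname{Rep}^{\rm unip}(\mathbf H_x,\kappa_x)$. ∎

### 5.5. Proof of Corollary C

Under the stated hypothesis on $p$, the main result of [DF] gives
$$\operatorname{Rep}(G(F))\simeq\prod_{G'}\operatorname{Rep}^0(G'(F))$$
for a family of tame twisted Levi subgroups $G'$. It holds over every $\mathbb Z[\mu_{4p^\infty},1/\sqrt p]$-algebra, in particular over $\Lambda$.

Inertia acts on the based root datum of $G'$ through a subquotient of an extension of a group of order dividing $e$ by $W_0$. So every prime dividing the ramification index of $G'$ divides $e|W_0|$. Apply Theorem B to each $G'$. ∎
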